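\documentclass[10pt]{amsart}
\usepackage[a4paper,text={147mm,230mm},centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[bookmarks]{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\g{\mathfrak{g}}
\def\ft{\mathfrak{t}}
\def\d{\partial}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
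\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Knots in arbitrary homology spheres]{Knots in arbitrary homology spheres which are not topologically concordant to knots in the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every integral homology 3-sphere other than $S^3$ contains knots which are not topologically concordant, in any homology cobordism, to any knot in $S^3$. These knots bound no PL disk in any topological homology 4-ball.
\end{abstract}

\maketitle

\section{Introduction}

Freedman \cite{Fre} proved that every integral homology 3-sphere bounds a contractible topological 4-manifold, so topological homology cobordism distinguishes no homology sphere from $S^3$. His theory also shows that knots with trivial Alexander polynomial are topologically slice, and J.~Davis \cite{DavJ} extended this to 2-component links of linking number one, with the Hopf link in place of the unknot. Kim, Krcatovich and Park \cite{KKP} studied the smooth concordance of such links by doing $1$-surgery on one component, which turns the other component into a knot in a homology sphere. We call knots $K\subset Y$ and $K'\subset Y'$ in homology spheres \emph{topologically concordant} if they cobound a locally flat annulus in some topological integral homology cobordism from $Y$ to $Y'$.

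In the smooth category, the ambient homology sphere is known to matter. Confirming a conjecture of Zeeman \cite{Zee}, Akbulut \cite{Akb} found a knot in the boundary of a contractible 4-manifold which bounds no PL disk in that manifold. Answering a question of Matsumoto \cite[Problem 1.31]{Kir}, Levine \cite{Lev} found a knot in the boundary of a contractible 4-manifold which is not smoothly concordant to any knot in $S^3$. Further examples were given by Hom, Levine and Lidman \cite{HLL} and by Hom, Stoffregen and Zhou \cite{HSZ}. All of these lie in specially chosen homology spheres, and they are detected by smooth invariants.

C.~Davis \cite[Question 1.1]{DavC} asked whether every knot in a homology sphere is topologically concordant to a knot in $S^3$. He proved that this holds modulo every term of the Cochran-Orr-Teichner filtration \cite{COT}, and he conjectured that the answer is yes. More precisely, one can ask which homology spheres contain only knots that are concordant to knots in $S^3$. We show that this property characterizes the 3-sphere.

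\begin{theoremalpha}\label{thm:A}
Let $Y$ be an integral homology $3$-sphere which is not homeomorphic to $S^3$. Then $Y$ contains infinitely many, pairwise non-concordant knots, none of which is topologically concordant to a knot in $S^3$.
\end{theoremalpha}

As far as we know, the smooth version of Theorem~\ref{thm:A}, which follows at once, is also new. Theorem~\ref{thm:A} implies that the phenomenon predicted by Zeeman occurs in \emph{every} compact contractible 4-manifold whose boundary is not $S^3$, even topologically (Corollary~\ref{cor:PL}). It also implies that every nontrivial knot is a component of a 2-component link in which that component cannot be unknotted by a topological concordance (Corollary~\ref{cor:link}).

The proof has two ingredients. The first is an extension theorem for unitary representations. Roughly, a path of representations of a 3-manifold group is \emph{definite} if it starts at a nontrivial abelian representation and extends over a 4-manifold whose twisted intersection forms are positive definite. See Definition~\ref{def:definite} for the precise conditions.

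\begin{theoremalpha}\label{thm:B}
Let $N$ be a rational homology $3$-sphere, and let $\rho_s$ be a definite path of $SU(n)$-representations for a filling of $N$. Let $W$ be a topological integral homology cobordism from $N$ to $N'$. Then, for every $s$, the representation of $\pi_1(N)$ given by $\rho_s$ extends to a representation of $\pi_1(W)$ which is nontrivial on $\pi_1(N')$.
\end{theoremalpha}

The second ingredient produces such a path from a finite quotient of $\pi_1(Y)$.

\begin{theoremalpha}\label{thm:C}
Let $Y\neq S^3$ be an integral homology $3$-sphere. There are a knot $K\subset Y$ with meridian $\mu$, an integer $f\ne0$, a filling of the surgery $Y_f(K)$, and a continuous path of $SU(n)$-representations $\rho_s$, $0\le s\le4$, which is definite for $0\le s<4$ and satisfies $\rho_4(\mu)=1$.
\end{theoremalpha}

A knot group in $S^3$ is normally generated by a meridian, so these two theorems together obstruct concordance to a knot in $S^3$.

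The proof of Theorem~\ref{thm:B} counts solutions of equations in a compact Lie group, as in Gerstenhaber and Rothaus \cite{GR}. It imitates the use of reducible connections by Fintushel and Stern \cite{FS} and Mati\'c \cite{Mat} in the case where the instantons have zero energy and are therefore flat. The closest earlier extension theorem that we know is due to Imori \cite{Imo}, who used instantons to extend $SU(2)$-representations of torus knot groups over smooth concordances. To dispense with a smooth structure, we borrow from Borisov and Joyce \cite{BJ} and Oh and Thomas \cite{OT} the idea that isotropic obstructions are detected by half of the equations. Theorem~\ref{thm:C} relies on a theorem of Zentner \cite{Zen} and on the clasp moves of Wall realization \cite{Wal}, used much as by Kim and Ruberman \cite{KR}.

Section~\ref{sec:obstruction} introduces definite paths and proves Theorem~\ref{thm:B}. Section~\ref{sec:construction} constructs the knots and proves Theorem~\ref{thm:C}. Theorem~\ref{thm:A} and its corollaries are deduced in Section~\ref{sec:main}.

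\section{A topological analogue of the Fintushel-Stern obstruction}\label{sec:obstruction}

\subsection{Definite paths of representations}

Manifolds are compact and oriented. Let $G=SU(n)$ with $n\ge2$, and fix an invariant inner product on its Lie algebra $\g$. A representation $\sigma$ of a fundamental group into $G$ gives an orthogonal local system $\g_\sigma$. We write $b^+$, $b^-$ and $b^0$ for the numbers of positive, negative and zero eigenvalues of a real quadratic form.

\begin{definition}
A \emph{filling} of a rational homology 3-sphere $N$ is a connected smooth 4-manifold $C$, together with classes $S_1,\dots,S_k\in\pi_2(C)$, such that
\[\d C=N\sqcup-L_1\sqcup\dots\sqcup-L_r\]
for some lens spaces $L_i$, and $\pi_1(N)\to\pi_1(C)$ is onto. We write $\Gamma=\pi_1(C)$, and we let $u_i\in\Gamma$ be the image of a generator of $\pi_1(L_i)$.
\end{definition}

For $\sigma\colon\Gamma\to G$, the classes $S_i$ define a map $\g^k\to H_2(C;\g_\sigma)$. We call its image the \emph{span of the spheres}. The intersection form pulls back to a form $\Lambda_\sigma$ on $\g^k$, which is the equivariant intersection matrix of the $S_i$ evaluated in $\g_\sigma$.

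\begin{definition}\label{def:definite}
A continuous path $\rho_s\colon\Gamma\to G$, $0\le s<a$, is \emph{definite} if the following hold.
\begin{enumerate}
\item[(D1)] The image of $\rho_0$ is abelian and nontrivial.
\item[(D2)] There is an integer $\beta$ such that $\Lambda_\sigma$ is nonsingular with $b^-(\Lambda_\sigma)=\beta$ for every $\sigma\colon\Gamma\to G$ with $\sigma(u_i)$ conjugate to $\rho_0(u_i)$ for all $i$.
\item[(D3)] For every $s$, the intersection form on $H_2(C;\g_{\rho_s})$ is positive definite on the orthogonal complement of the span of the spheres.
\end{enumerate}
\end{definition}

Since $u_i$ has finite order, the conjugacy class of $\rho_s(u_i)$ does not depend on $s$.

\subsection{An index formula}

Let $X$ be a connected topological 4-manifold with $\d X=\d C$, and let $\sigma\colon\pi_1(X)\to G$. Write $h^j$ for the dimension of the $j$th cohomology with coefficients in $\g_\sigma$. Since $h^1(L_i)=h^2(L_i)=0$, we have
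\[H^2(X,N;\g_\sigma)\cong H^2(X,\d X;\g_\sigma)\cong H_2(X;\g_\sigma).\]
Using the intersection form on this space, define
\[I(X,\sigma)=b^-+b^0-h^1(X,N).\]

\begin{lemma}\label{lem:index}
Suppose that $X$ and $C$ have the same Euler characteristic and signature, and that $\sigma$ and $\rho\colon\Gamma\to G$ have conjugate restrictions to each boundary component. Then $I(X,\sigma)=I(C,\rho)$.
\end{lemma}

\begin{proof}
Let $t$ be the rank of $H^1(X;\g_\sigma)\to H^1(N;\g_\sigma)$. Duality and the exact sequences of $(X,\d X)$, $(X,N)$ and $(X,\d X,N)$ give
\begin{align*}
b^0&=h^1(N)-t,\\
h^1(X,N)&=h^0(N)-h^0(X)+h^1(X)-t,\\
h^3(X)&=h^1(X,\d X)=h^1(X,N)+\textstyle\sum_i h^0(L_i).
\end{align*}
We also have $h^2(X)=\chi(X)\dim G-h^0(X)+h^1(X)+h^3(X)$ and $2(b^-+b^0)=h^2(X)+b^0-\sign(X;\g_\sigma)$. Therefore
\[2I(X,\sigma)=\chi(X)\dim G-\sign(X;\g_\sigma)+h^1(N)-h^0(N)+\textstyle\sum_i h^0(L_i).\]
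The same formula holds for $(C,\rho)$, so it remains to compare the twisted signatures.

The local systems glue to an orthogonal local system on the closed manifold $X\cup_\d-C$, which has signature zero. On a closed 4-manifold, the signature with coefficients in an orthogonal local system is the rank times the ordinary signature. For smooth manifolds this follows from the index theorem \cite{AS}. The topological case follows because a connected sum with a suitable simply connected manifold is smoothable \cite[Section 8.6]{FQ}. Now $\sign(X;\g_\sigma)=\sign(C;\g_\rho)$ by Novikov additivity.
\end{proof}

\subsection{Obstruction cocycles}

Let $X_0$ be a finite connected complex, and let $X^+$ be obtained from $X_0$ by attaching finitely many cells of positive dimension. Let $c_j$ be the number of these cells of dimension $j$, and let $X_1$ be the union of $X_0$ and the 1-cells. Evaluation on the attaching loops of the 2-cells defines a polynomial map
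\[R\colon\Hom(\pi_1(X_1),G)\longrightarrow G^{c_2},\qquad R^{-1}(1)=\Hom(\pi_1(X^+),G).\]
Near $R^{-1}(1)$, put $F=\log R\in\g^{c_2}$. When $R(\sigma)=1$, we identify $\g^{c_2}$ with the cellular cochain group $C^2(X^+,X_0;\g_\sigma)$.

\begin{lemma}\label{lem:isotropic}
Suppose that $\sigma_j\to\sigma$, that $R(\sigma)=1\ne R(\sigma_j)$, and that $F(\sigma_j)/|F(\sigma_j)|\to\phi$. Then $\phi$ is a cocycle, and its cup square vanishes in $H^4(X^+,X_0;\R)$.
\end{lemma}

\begin{proof}
Apply the Nash curve selection lemma \cite[Proposition 8.1.13]{BCR} to the graph of $(R-1)/|R-1|$. We obtain a real analytic arc $\sigma_\epsilon$ in $\Hom(\pi_1(X_1),G)$, starting at $\sigma$, with
\[R(\sigma_\epsilon)=1+c\,\epsilon^\kappa\phi+O(\epsilon^{\kappa+1})\]
for some $c>0$ and $\kappa\geq1$. Let $G_j$ be the group of points of $G$ over $\R[\epsilon]/(\epsilon^j)$. The Taylor series of $\sigma_\epsilon$ gives homomorphisms $\pi_1(X_1)\to G_{2\kappa+1}$ and $\pi_1(X^+)\to G_\kappa$ which agree modulo $\epsilon^\kappa$.

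Replace $(X^+,X_1)$ by a homotopy equivalent pair consisting of a smooth manifold $M$ and a compact codimension zero submanifold $M_1$. The two homomorphisms define flat principal bundles over $M_1$ and $M$. The kernel of $G_j\to G$ is contractible. Hence we can reduce the structure group of the first bundle to $G$, and extend the induced reduction of the second bundle over $M$. The two flat connections then become polynomials in $\epsilon$, whose constant term is the flat connection $A_0$ with holonomy $\sigma$.

Extend the coefficients of $\epsilon^\kappa,\dots,\epsilon^{2\kappa}$ from $M_1$ to $M$ arbitrarily. This gives a family of connections $A=A_0+\epsilon a_1+\dots+\epsilon^{2\kappa}a_{2\kappa}$ on $M$ whose curvature satisfies
\[F_A=\epsilon^\kappa\Omega+O(\epsilon^{\kappa+1})\ \text{ on }M,\qquad F_A=O(\epsilon^{2\kappa+1})\ \text{ on }M_1.\]
The form $\Omega$ vanishes on $M_1$, and $d_{A_0}\Omega=0$ by the Bianchi identity. It therefore defines an element of $H^2(X^+,X_1;\g_\sigma)$, which is the group of cellular 2-cocycles of $(X^+,X_0)$. Over a 2-cell we can gauge $A$ to the form $\epsilon^\kappa a+O(\epsilon^{\kappa+1})$. Then $\Omega=da$, and Stokes' theorem compares the integral of $\Omega$ with the holonomy around the boundary. Thus this cocycle is $\pm c\phi$.

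Finally, take the coefficient of $\epsilon^{2\kappa-1}$ in the Chern-Weil identity
\[\tfrac{d}{d\epsilon}\langle F_A\wedge F_A\rangle=2\,d\bigl\langle\tfrac{dA}{d\epsilon}\wedge F_A\bigr\rangle.\]
It expresses $2\kappa\langle\Omega\wedge\Omega\rangle$ as the differential of a form which vanishes on $M_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Fix a parameter value $s_0$. After a conjugation, $\rho_0$ takes values in the diagonal torus $T\subset G$, with Lie algebra $\ft$. Let
\[X=W\cup_{N'}-W\cup_NC.\]
Then $\d X=\d C$, and the boundary component $N$ lies in the first copy of $W$. The inclusion $C\to X$ is an isomorphism on integral homology, and $H_1(N)\to H_1(X)$ is onto.

Let $X^+$ be obtained from $X$ by attaching 3-cells along $S_1,\dots,S_k$. Compact manifolds have finite homotopy type \cite{Wes}. So, up to homotopy, $X^+$ is obtained from $X_0=N\vee L_1\vee\dots\vee L_r$ by attaching finitely many cells of positive dimension. We use the notation of the previous subsection.

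\subsubsection*{Step 1: the equations}
Let $\mathcal C_i\subset G$ be the conjugacy class of $\rho_0(u_i)$, and let
\[U=\mathcal C_1\times\dots\times\mathcal C_r\times G^{c_1}.\]
A point $(s,v)\in[0,s_0]\times U$ determines a representation of $\pi_1(X_1)$ which is given by $\rho_s$ on $\pi_1(N)$. Thus we may regard $R$ and $F$ as functions of $(s,v)$. Let $Z$ be the set of points at which $R=1$ and the resulting representation of $\pi_1(X)$ is nontrivial on $\pi_1(N')$. Since $H^1(N';\R)=0$, the trivial representation is an isolated point of $\Hom(\pi_1(N'),G)$. Hence $Z$ is compact, and it is open in $R^{-1}(1)$. We must show that $Z$ meets $\{s_0\}\times U$.

Let $z=(s,v)\in Z$ correspond to $\sigma\colon\pi_1(X)\to G$. Consider the complex
\[T_vU\xrightarrow{\ d\ }\g^{c_2}\xrightarrow{\ \delta\ }\g^{c_3},\]
where $d$ is the derivative of $F$ in $v$ and $\delta$ is the cellular coboundary. We have $H^1(X_0,N;\g_\sigma)=\bigoplus_iT\mathcal C_i$ and $H^2(X_0,N;\g_\sigma)=0$. So the exact sequence of $(X^+,X_0,N)$ gives
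\[\ker d\cong H^1(X,N;\g_\sigma),\qquad H:=\ker\delta/\im d\cong H^2(X^+,N;\g_\sigma).\]
By duality, $H$ is the orthogonal complement of the span of the spheres in $H_2(X;\g_\sigma)$.

The restriction of $\sigma$ to $\Gamma$ may differ from $\rho_s$, but (D2) applies to it. Hence $b^-(H)+b^0(H)=I(X,\sigma)+\dim\ker d-\beta$. Lemma~\ref{lem:index} gives $I(X,\sigma)=I(C,\rho_s)$. This equals $\beta$ by (D2) and (D3), because the surjectivity of $\pi_1(N)\to\Gamma$ gives $h^1(C,N)=0$. Thus $b^-(H)+b^0(H)=\dim\ker d$, or equivalently
\begin{equation}\label{eq:rank}
\rank\delta+b^+(H)=c_2\dim G-\dim U\qquad\text{at every }z\in Z.
\end{equation}

\subsubsection*{Step 2: discarding equations}
Choose an equivariant cellular diagonal approximation and a cycle representing $[X]$. They give a continuous family of quadratic forms $q_z$ on $\g^{c_2}$, $z\in Z$, which evaluate the cup square of a cocycle on $[X]$. The form $q_z$ induces the intersection form on $H$. For $\lambda>0$, put
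\[q_{z,\lambda}(\phi)=q_z(\phi)+\lambda|\delta\phi|^2.\]
Restricting to $\ker\delta$ shows that
\begin{equation}\label{eq:bound}
b^+(q_{z,\lambda})\le\rank\delta+b^+(H).
\end{equation}
Take the sum of a maximal positive subspace of $\ker\delta$ and a complement of $\ker\delta$. For large $\lambda$, the form $q_{z,\lambda}$ is positive definite on this sum, and it remains so for nearby $z$ and larger $\lambda$. By \eqref{eq:rank} and compactness, there is one $\lambda$ for which equality holds in \eqref{eq:bound} at every $z\in Z$. The sums $P_z$ of the positive eigenspaces of $q_{z,\lambda}$ then form a continuous subbundle of $Z\times\g^{c_2}$ of corank $\dim U$.

The group $A$ of diagonal matrices with entries $\pm1$ acts by conjugation on $\{0\}\times U$ and on $\g^{c_2}$, and all our data are equivariant over $s=0$. Extend $P$ to a subbundle over an open neighborhood $\mathcal O$ of $Z$ in $[0,s_0]\times U$, equivariantly over $s=0$. Then $F$ defines a section $\overline F$ of the bundle $E=\g^{c_2}/P$, which has rank $\dim U$.

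After shrinking $\mathcal O$, the zero set of $\overline F$ is exactly $Z$. Otherwise there would be points converging to some $z\in Z$ at which $F$ is a nonzero element of $P$. By Lemma~\ref{lem:isotropic}, $P_z$ would contain a unit vector $\phi$ with $\delta\phi=0$ and $q_z(\phi)=0$. This contradicts the positivity of $q_{z,\lambda}$ on $P_z$.

\subsubsection*{Step 3: counting solutions}
Let $\mathcal O_s$ be the slice of $\mathcal O$ over $s$. As $Z$ is compact, the mod 2 count of zeros of $\overline F$ on $\mathcal O_s$ is defined and independent of $s$. It suffices to show that it is odd for $s=0$.

The $A$-fixed points of $Z$ over $s=0$ are representations into $T$. Since $H_1(N)\to H_1(X)$ is onto, there is at most one. There is exactly one, say $z_0$: the representation $\rho_0$ factors through $H_1(C)\cong H_1(X)$, and the resulting representation of $\pi_1(X)$ is nontrivial on $H_1(N')$ by (D1).

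At $z_0$ the local system splits as $\ft\oplus\ft^\perp$, where $\ft=\g^A$ has trivial holonomy. On the $\ft$-part, $d$ is injective because $H^1(X,N;\R)=0$, and the form on $H$ is positive definite by (D3). The bound \eqref{eq:bound} holds for each of the two parts and is an equality for their sum, so it is an equality for each. It follows that $P_{z_0}^A$ has dimension $(c_2-c_1)\dim\ft$. It meets $\im d$ trivially, since $q_{z_0,\lambda}$ vanishes on $\im d$. Therefore the restriction of $\overline F$ to the fixed set $\mathcal O_0^A$ is a section of $E^A$ with a single zero $z_0$, where its derivative exists and is an isomorphism.

We may shrink $\mathcal O_0$ so that $\mathcal O_0^A$ is an open disk. The section $\overline F$ defines a compactly supported equivariant Euler class with $\F_2$ coefficients. Its integral lies in $H^0(BA;\F_2)=\F_2$ and equals the count of zeros. By the localization formula (see \cite{AP}), this integral is
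\[\frac{e(E_{z_0}/E_{z_0}^A)}{e(T_{z_0}U/(T_{z_0}U)^A)}\]
in the field of fractions of $H^*(BA;\F_2)$. The numerator and denominator are Euler classes of representations without trivial summands, so they are products of nonzero linear forms. The count is therefore nonzero. This proves Theorem~\ref{thm:B}.\qed

\section{Construction of definite paths}\label{sec:construction}

Throughout this section, $Y$ is an integral homology 3-sphere other than $S^3$.

\subsection{Finite quotients}

\begin{lemma}\label{lem:quotient}
There is an epimorphism $\psi\colon\pi_1(Y)\to PSL_2(\F_p)$ for some prime $p\ge5$.
\end{lemma}

\begin{proof}
Zentner \cite{Zen} proved that $\pi_1(Y)$ has an irreducible representation $\alpha$ in $SL_2(\C)$. Choose $\gamma$ with $\alpha(\gamma)\ne1$. Let $\mathcal R\subset\C$ be a finitely generated ring containing the entries of the image of $\alpha$ and the inverse of a nonzero entry of $\alpha(\gamma)-1$. By the Nullstellensatz, $\mathcal R$ maps to a number field, and hence to $\F_p$ for all but finitely many of the primes which split completely in that field. We obtain a nontrivial homomorphism $\pi_1(Y)\to SL_2(\F_p)$. As $\pi_1(Y)$ is perfect, its image in $PSL_2(\F_p)$ is nontrivial and perfect. By Dickson's classification \cite[II.8]{Hup}, this image is $PSL_2(\F_p)$ or $A_5\cong PSL_2(\F_5)$.
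\end{proof}

Fix $\psi$, put $Q=PSL_2(\F_p)$, and fix an involution $q\in Q$. By a \emph{cyclic idempotent} we mean an idempotent in the real group ring of a cyclic subgroup of $Q$. Such an idempotent is fixed by the standard involution $x\mapsto\overline x$.

\begin{lemma}\label{lem:cyclic}
\begin{enumerate}
\item The group $H_3(Q;\Z)$ is generated by the images of the groups $H_3(Q';\Z)$ for cyclic subgroups $Q'$.
\item For every real representation $V$ of $Q$, there are $a\ge0$ and cyclic idempotents $e_1,\dots,e_k$ such that
\[V\oplus(\R Q)^a\cong\R Qe_1\oplus\dots\oplus\R Qe_k\oplus D,\]
where $D$ is a sum of pairwise non-isomorphic nontrivial irreducible representations.
\item Any such $D$ embeds in $\R Q(1+q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the subgroup structure of $Q$ from \cite[II.8]{Hup}, and we count the Klein four-group as dihedral. A cyclic or dihedral group $J$ acts on $S^2$ by rotations, with cyclic stabilizers.

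(1) The Sylow subgroups of $Q$ are cyclic or dihedral, so it suffices to treat such a group $J$. As $H_3(J)$ is finite, the Gysin sequence shows that $H_3(S^2\times_JEJ)\to H_3(J)$ is onto. The space $S^2\times_JEJ$ is homotopy equivalent to a surface with classifying spaces of cyclic stabilizers attached along its boundary circles. The Mayer-Vietoris sequence gives the claim.

(2) The Berman-Witt theorem \cite[Section 12.6]{Ser} says that $RO(Q)$ is generated by representations induced from subgroups $J=J_1\rtimes J_2$, where $J_1$ is cyclic, $J_2$ has prime power order prime to $|J_1|$, and each element of $J_2$ centralizes or inverts $J_1$. Every such $J\subset Q$ is cyclic or dihedral. This is clear if $J_1=1$. If $|J_1|=p$, then $J_2$ acts faithfully on $J_1$, so $|J_2|\le2$. In the remaining cases the normalizer of $J_1$ is dihedral.

The Euler characteristic of an equivariant triangulation of $S^2$ gives a relation $2=\sum\pm\Ind_{J'}^J1$ in $RO(J)$ with $J'$ cyclic. By the projection formula, every element of $2RO(Q)$ is an integral combination of classes $[\R Qe]$ with $e$ a cyclic idempotent.

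After adding one copy of $\R Q$ to $V$ if necessary, the trivial representation has even multiplicity. Then $[V]=2x+[D]$ with $D$ as in the statement. Expand $2x$, and replace each term $-[\R Qe]$ by $[\R Q(1-e)]-[\R Q]$.

(3) Since $Q$ is nonabelian and simple, $q$ does not act as $-1$ in any representation. So every irreducible representation has a nonzero $q$-fixed vector, and Frobenius reciprocity applies.
\end{proof}

\subsection{A 4-manifold with finite fundamental group}

We will consider manifolds obtained by attaching 2-handles to a connected manifold $B$, where $B$ is the union of collars $L_i\times[0,1]$ and some 1-handles. We write $\d_+B$ for the boundary component of $B$ to which the 2-handles are attached.

For any orthogonal local system $V$ we have $H_2(B;V)=0$. So a class $x\in H_2(B\cup\text{2-handles};V)$ is determined by its coefficients $x_j\in V$ on the 2-handles. We let the fundamental group act on $V$ on the right. The real group rings of the $\pi_1(L_i)$ are semisimple. Hence both the equations satisfied by the $x_j$ and the intersection form are given by fixed matrices over the real group ring, and they vary continuously with $V$.

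\begin{proposition}\label{prop:C0}
There is a smooth $4$-manifold $C_0=B_0\cup(\text{$2$-handles})$ of this kind, with $\d C_0=Y\sqcup-L_1\sqcup\dots\sqcup-L_r$, $r\geq 1$, and $\pi_1(C_0)=Q$, which has the following properties. The group $\Pi=\pi_1(B_0)$ is the free product of a free group and cyclic groups $\langle u_i\rangle$ of orders $p_i>1$, and each $\langle u_i\rangle$ injects in $Q$. The $2$-handles are divided into \emph{ordinary} and \emph{spherical} ones. The spherical ones are attached along null-homotopic curves in $\d_+B_0$, and so they define classes $S_1,\dots,S_k\in\pi_2(C_0)$ with an intersection matrix $\Lambda$ over $\Z\Pi$. Moreover:
\begin{enumerate}
\item There is a matrix $E$ over the kernel of $\Z\Pi\to\Z Q$ such that $\Lambda'=\Lambda+E+\overline E{}^T$ is nonsingular in every orthogonal representation of $\Pi$, with $b^-$ depending only on the restrictions of the representation to the subgroups $\langle u_i\rangle$.
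\item The form on $H_2(C_0;\R)$ is positive definite on the orthogonal complement of the spheres.
\item There are elements $\ell_j\in\Z Q(1+q)$ of augmentation zero, indexed by the ordinary handles, with the following property. If $V$ is an orthogonal representation of $Q$, and $x\in H_2(C_0;V)$ is orthogonal to the spheres and satisfies $\sum_jx_j\ell_j=0$, then $x\cdot x\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\Omega_3^{SO}(BQ)\cong H_3(Q)$. By Lemma~\ref{lem:cyclic}(1), there is a connected bordism $C_0$ over $BQ$ from a union of lens spaces, whose fundamental groups inject in $Q$, to $(Y,\psi)$. By adding pairs $L\sqcup-L$, we may assume that every cyclic subgroup of $Q$ is conjugate to the image of some $\pi_1(L_i)$.

Choose a handle decomposition relative to the lens spaces without 0- or 4-handles. Its 3-handles are 1-handles when viewed from $Y$. As $\psi$ is onto, we can slide these 1-handles so that their core circles map trivially to $Q$. Surgery on the core circles replaces them by 2-handles. Next, attach 2-handles which kill the kernel of $\pi_1(C_0)\to Q$, each together with a 0-framed meridian. Now $C_0$ has the required form and $\pi_1(C_0)=Q$.

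The space $H_2(C_0;\R Q)=\pi_2(C_0)\otimes\R$ carries a $Q$-invariant symmetric form. By its \emph{negative part} we mean a maximal negative definite subrepresentation, which is well defined up to isomorphism. Apply Lemma~\ref{lem:cyclic}(2), and take the connected sum with $a$ copies of $\overline{\C P}{}^2$ and $k$ copies of $\C P^2$. The negative part is then $\bigoplus_i\R Qe_i\oplus D$, and there is a positive definite subrepresentation $(\R Q)^k$ orthogonal to it. An invariant positive definite form on a representation is unique up to isomorphism. Hence there are $b_1,\dots,b_k\in\pi_2(C_0)\otimes\R$ whose intersection matrix over $\R Q$ is $\diag(1-2e_i)$.

Approximate $b_i$ by $b_i'/M$, with $b_i'\in\pi_2(C_0)$ and $M$ a large integer. The class $b_i'$ is represented by a product of conjugates of attaching words and their inverses which is trivial in $\Pi$. For each $i$, add a $(+1)$-framed unknotted 2-handle and slide it over the old handles as prescribed by this product. The new handles are the spherical ones, and the old handles are the ordinary ones.

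Let $\Lambda_Q$ be the image of $\Lambda$ over $\Z Q$. We measure a matrix over a group ring by the sum of the absolute values of all its coefficients. With good enough approximations, $M^{-2}\Lambda_Q-\diag(1-2e_i)$ has norm less than $1$. In particular, the span of the spheres is nonsingular with negative part $\bigoplus_i\R Qe_i$. Its orthogonal complement $H'$ has negative part $D$.

(1) The diagonal entries of $\Lambda$, and so those of $\Lambda_Q$, have the form $c+x+\overline x$ with $c\in\Z$. Lift $e_i$ to an idempotent $\tilde e_i$ in the real group ring of a finite cyclic subgroup of $\Pi$. Lift $\Lambda_Q$ term by term to a hermitian matrix $\Lambda'$ over $\Z\Pi$ with diagonal entries of the same form, using elements of this subgroup in the $i$th diagonal entry whenever possible. Then $M^{-2}\Lambda'-\diag(1-2\tilde e_i)$ has norm less than $1$. In any orthogonal representation, $1-2\tilde e_i$ is a symmetric involution. So $\Lambda'$ is nonsingular there, and $b^-$ is the sum of the ranks of the $\tilde e_i$.

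It remains to find $E$. The entries of $\Lambda'-\Lambda$ map to zero in $\Z Q$, so only the diagonal needs an argument. If $c+x+\overline x$ maps to zero, then $c$ is even, and we may absorb it into $x$. The image of $x$ is then skew, so it equals $y-\overline y$ for some $y\in\Z Q$. Choose a lift $y'\in\Z\Pi$ of $y$. Subtracting $y'-\overline{y'}$ from $x$ puts $x$ in the kernel without changing $x+\overline x$.

(2) The form on $H_2(C_0;\R)$ is nonsingular because $\d C_0$ consists of rational homology spheres, and $D$ has no trivial summand.

(3) Write $H'$ as an orthogonal sum $H^0\oplus H^+\oplus H^-$ of its radical and of positive and negative definite subrepresentations. By Lemma~\ref{lem:cyclic}(3), there is a module map $H'\to\R Q(1+q)$ which is injective on $H^-\cong D$ and zero on $H^0\oplus H^+$. The subspaces $H'$ and $H^0$ are rational. So we can approximate this map by a rational module map $\ell$ which vanishes on $H^0$ and on the invariant vectors.

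If the approximation is close, the $H^-$-component of any $x\in\ker\ell$ is small compared with its $H^+$-component. Thus the form is positive semidefinite on $\ker\ell$. Taking the coefficients on the ordinary handles embeds $H'$ in a free module. Extend $\ell$ over this free module, still rational and zero on invariant vectors, and clear denominators. Let $\ell_j$ be its value on the $j$th ordinary handle. This proves (3) for $V=\R Q$, and the general case follows by decomposing $V$ into irreducibles.
\end{proof}

\subsection{A path of representations}

Put
\[N_Q=|Q|,\qquad n=6N_Q,\qquad m=12N_Q^2.\]
Let $\tau$ be the sum of six copies of the complex regular representation of $Q$. As $Q$ is perfect, $\tau$ takes values in $G=SU(n)$.

\begin{lemma}\label{lem:xi}
There is $\xi\in\g$ with the simple eigenvalues $\pm2\pi\sqrt{-1}\,j/m$, $1\le j\le3N_Q$, such that $\Ad_{\tau(q)}\xi=-\xi$ and no nonzero element of $\g$ commutes with $\Ad_{\tau(g)}\xi$ for all $g\in Q$.
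\end{lemma}

\begin{proof}
The eigenspaces $V^\pm$ of $\tau(q)$ both have dimension $3N_Q$. Choose orthonormal bases $a_j$ of $V^+$ and $b_j$ of $V^-$, and let $\xi$ act on $a_j\pm b_j$ by $\pm2\pi\sqrt{-1}\,j/m$. Then $\Ad_{\tau(q)}\xi=-\xi$.

Fix $g\ne1,q$. For $j\ne j'$ and any choice of signs, $\langle a_j\pm b_j,\tau(g)(a_{j'}\pm b_{j'})\rangle$ is a real analytic function of the bases. Suppose that it vanishes identically. Changing the signs of single basis vectors shows that each of its four terms vanishes identically. Then $\tau(g)$ preserves $V^\pm$ and is scalar on each, so it is a linear combination of $1$ and $\tau(q)$. This is false. Hence all these inner products are nonzero for generic bases.

An element of $\g$ which commutes with $\xi$ and $\Ad_{\tau(g)}\xi$ is diagonal in both eigenbases, and it has equal eigenvalues on non-orthogonal eigenvectors. It is therefore scalar, and so it is zero.
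\end{proof}

Let $\mu$ be a new generator, and put $\mu_*=\exp\xi$. We define $\rho_s\colon\Pi*\langle\mu\rangle\to G$ for $0\le s\le4$ as follows.
\begin{itemize}
\item For $s\le3$ let $\rho_s(\mu)=\mu_*$, and for $s\ge3$ let $\rho_s(\mu)=\exp((4-s)\xi)$.
\item For $s\le1$, send $u_i$ to $\mu_*^{m/p_i}$, and send the free generators of $\Pi$ to $1$.
\item For $s\ge2$, let $\rho_s|_\Pi$ be the composition of $\Pi\to Q$ and $\tau$.
\item For $1\le s\le2$, interpolate continuously on $\Pi$.
\end{itemize}
The interpolation exists because $\mu_*^{m/p_i}$ and $\tau(u_i)$ are conjugate: in each of them, all the $p_i$th roots of unity occur as eigenvalues with equal multiplicity.

Choose a lift $\tilde g\in\Pi$ of each $g\in Q$, and put $\omega=\mu\,\tilde q\,\mu\,\tilde q^{-1}$. Then $\rho_0(\omega)=\mu_*^2$, and $\rho_s(\omega)=1$ for $s\ge2$. Let $w_j\in\Pi$ be the attaching word of the $j$th ordinary handle. We have $\rho_0(w_j)=\mu_*^{12N_Qt_j}$ for some $t_j\in\Z$. Replace $\ell_j$ by
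\[\ell_j-6t_j\sum_{g\in Q}g\in\Z Q(1+q).\]
The implication in Proposition~\ref{prop:C0}(3) still holds. Indeed, the added term acts as zero on nontrivial irreducible representations, and part (2) covers the trivial one. Write the new $\ell_j$ as $\sum_g\ell_{j,g}\,g$, and put
\[\omega_j=\prod_{g\in Q}\tilde g\,\omega^{\ell_{j,g}}\,\tilde g^{-1}.\]
By the choice of $t_j$,
\begin{equation}\label{eq:ends}
\rho_s(\omega_jw_j)=1\qquad\text{for }s\le1\text{ and for }s\ge2.
\end{equation}

We correct the failure of \eqref{eq:ends} for $1<s<2$ with further generators. Put $\nu=\mu^{m/6}$ and $\nu_*=\mu_*^{m/6}$. For a new generator $y$, let
\[\theta(y)=y\cdot\nu y^{-1}\nu^{-1}\cdot\nu^2y\nu^{-2}.\]
This word reduces to $y$ when $\mu$ is set equal to $1$.

Let $\mathcal E$ be the set of $\eta\in\g$ for which $\eta$, $\Ad_{\nu_*}\eta$ and $\Ad_{\nu_*}^2\eta$ commute and have alternating sum zero. An \emph{auxiliary path} is a path $\exp(\varphi(s)\eta)$, where $\eta\in\mathcal E$ and $\varphi\colon[0,4]\to\R$ is continuous and vanishes on $\{0\}\cup[3,4]$. If $\rho_s(y)$ is an auxiliary path, then $\rho_s(\theta(y))=1$ for all $s$. Let $\mathcal K$ be the group generated by the auxiliary paths under pointwise multiplication.

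\begin{lemma}\label{lem:auxiliary}
\begin{enumerate}
\item For every $c\in G$, some element of $\mathcal K$ is equal to $c$ on $[1,2]$.
\item Every continuous path $e\colon[0,4]\to G$ which equals $1$ outside $[1,2]$ lies in $[\mathcal K,\mathcal K]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $N_Q$ is even, the six eigenspaces $V_j$ of $\nu_*$, $j\in\Z/6$, have the same dimension. So in a suitable basis $\nu_*$ is a sum of cyclic permutation matrices of order six. In this basis, let $\eta$ be diagonal with the entries $\sqrt{-1}\cos(j\pi/3)$, $j\in\Z/6$, in each block. Then $\eta\in\mathcal E$, and $\eta$ has a nonzero component in each $\Hom(V_j,V_{j\pm1})$.

These twelve spaces are pairwise non-isomorphic irreducible representations of the centralizer of $\nu_*$ in $U(n)$, and this centralizer preserves $\mathcal E$. Hence the complex span of $\mathcal E$ contains all of them, and $\mathcal E$ generates the Lie algebra $\g$. The corresponding one-parameter subgroups therefore generate $G$, and (1) follows.

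(2) As $\g$ is simple, it has a basis of vectors $\Ad_{c_i}(\eta-\Ad_{c_i'}\eta)$ with $c_i,c_i'\in G$. The map
\[(\varphi_i)_i\longmapsto\prod_ic_i\,[\exp(\varphi_i\eta),c_i']\,c_i^{-1}\]
is then a local diffeomorphism at $0$. If $e$ is uniformly close to $1$, it is the image of continuous functions $\varphi_i(s)$ which vanish outside $[1,2]$. Replacing $c_i$ and $c_i'$ by the elements of $\mathcal K$ from (1) shows that $e\in[\mathcal K,\mathcal K]$. Since $G$ is simply connected, a general $e$ is a finite product of paths of this kind.
\end{proof}

By \eqref{eq:ends} and Lemma~\ref{lem:auxiliary}(2), we can choose finitely many generators $y_l$, auxiliary paths $\rho_s(y_l)$, and words $\kappa_j$ in the commutator subgroup of the free group on the $y_l$, such that
\[\rho_s(w_j\kappa_j\omega_j)=1\qquad\text{for all }j\text{ and all }s.\]
By Lemma~\ref{lem:auxiliary}(1), after including more $y_l$ we may assume that the $\rho_s(y_l)$ have no common nonzero fixed vector in $\g$ for $1\le s\le2$. We have constructed a path of representations $\rho_s$ of
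\[\Gamma=\bigl\langle\,\Pi,\ \mu,\ y_l\ \bigm|\ w_j\kappa_j\omega_j,\ \theta(y_l)\,\bigr\rangle.\]
Killing $\mu$ gives the group $Q$. Let $\Gamma_0$ be the kernel of $\Gamma\to Q$, that is, the normal closure of $\mu$. It contains the $y_l$.

\begin{lemma}\label{lem:fixed}
For $0\le s<4$, every vector in $\g$ which is fixed by $\rho_s(\Gamma_0)$ is fixed by $\rho_s(\Gamma)$. For $1\le s<4$, the only such vector is zero.
\end{lemma}

\begin{proof}
For $s\le1$, the group $\rho_s(\Gamma)$ is generated by the images of $\mu$ and the $y_l$. For $1\le s\le2$, we use the choice of the $y_l$. For $2\le s<4$, the element $\rho_s(\mu)$ has simple eigenvalues and the same eigenvectors as $\xi$, so Lemma~\ref{lem:xi} applies to its conjugates by $\tau(Q)$.
\end{proof}

\subsection{The knot and its filling}

For each $y_l$, add to $C_0$ a 1-handle $y_l$ and a cancelling 2-handle, which we call \emph{auxiliary}. Slide the ordinary handles over the auxiliary ones so that their attaching words become $w_j\kappa_j$. Let $B_1$ be the union of $B_0$ and the new 1-handles.

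Choose a small unknot $K\subset\d_+B_1$ away from the attaching link, and regard it as a dotted circle. This adds one more 1-handle to $B_1$, giving a manifold $B$. The new generator of $\pi_1(B)$ is the meridian $\mu$ of $K$, and $\d_+B$ is the result of $0$-surgery on $K$.

We will change the attaching link in the complement of $K$. We call a change \emph{invisible} if it preserves the framed isotopy class of the link in $\d_+B_1$, where $K$ is ignored. Let $C$ be obtained by attaching the 2-handles to $B$ after any invisible changes. Then $C_0$ is the union of $C$ and a 2-handle attached along $\mu$. Moreover, the outer boundary component $N$ of $C$ is an integral surgery on a knot in $Y$, which we still call $K$, with meridian $\mu$. Since $C$ is obtained from $N\times[0,1]$ by attaching handles of index 2 and 3, the map $\pi_1(N)\to\pi_1(C)$ is onto.

We make two invisible changes. First, represent $\omega$ by a band sum of two meridians of $K$. This curve bounds a disk in $\d_+B_1$ which misses the link, and we frame it by this disk. Band sum the ordinary handles with parallel copies of $\omega$ so that their words become $w_j\kappa_j\omega_j$. Second, band sum the auxiliary handles with meridians of $K$ so that their words become $\theta(y_l)$. In both cases we take the bands to miss the spanning disks. Now $\pi_1(C)=\Gamma$. The spherical handles are unchanged, and they define classes $S_i\in\pi_2(C)$.

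\begin{lemma}\label{lem:end}
For all $s<4$ sufficiently close to $4$, the form on $H_2(C;\g_{\rho_s})$ is positive semidefinite on the orthogonal complement of the spheres.
\end{lemma}

\begin{proof}
For $s\ge3$, the representation $\rho_s$ sends $y_l$, $w_j$ and $\omega$ to $1$. Let $x\in H_2(C;\g_{\rho_s})$ have coefficients $x_j$ on the ordinary handles and $x_l'$ on the auxiliary handles. We compute $\d x$ by Fox calculus. The derivatives of $\kappa_j$ vanish at $y_l=1$, so the coefficient of the 1-handle $y_l$ is $x_l'(1-\nu+\nu^2)$. Hence $x_l'=0$ for $s$ near $4$.

The coefficient of the 1-handle $\mu$ is $\ell(x)(1+\mu q)$, where $\ell(x)=\sum_jx_j\ell_j$. The vector $\ell(x)$ is fixed by $q$. The operator $1+\mu q$ is injective on the $q$-fixed subspace at $s=4$, and hence for $s$ near $4$. Therefore $\ell(x)=0$.

Let $C'\subset C$ be the union of $B$ with the ordinary and spherical handles, so that $x$ comes from $C'$. Let $C^+$ be obtained from $C_0\natural(S^1\times D^3)$ by attaching a 2-handle along the framed curve $\omega$. Then $\rho_s$ extends over $C^+$, and it restricts to $\tau$ on $C_0$. Our first invisible change is a sequence of slides over this 2-handle, so $C'$ embeds in $C^+$.

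In the handle decomposition of $C^+$ before the slides, the coefficient of $x$ on the handle $\omega$ is $\ell(x)=0$. Thus $x$ comes from a class in $H_2(C_0;\g_\tau)$ with the same coefficients $x_j$ and the same intersection numbers. Proposition~\ref{prop:C0}(3) now applies.
\end{proof}

The next lemma lets us adjust the intersection forms without changing $Y$.

\begin{lemma}\label{lem:clasp}
Let $\Xi$ be a square matrix, indexed by the $2$-handles of $C$, with entries in the kernel of $\Z\Gamma\to\Z Q$. There is an invisible change which preserves the homotopy classes of the attaching circles in $\d_+B$ and which, for every local system, adds $\Xi+\overline\Xi{}^T$ to the matrix of the intersection form.
\end{lemma}

\begin{proof}
Push a finger from the $i$th attaching circle along an arc and through the $j$th attaching circle, where $i=j$ is allowed, and carry the framing along. The trace of this regular homotopy has one double point. So the matrix changes by $\pm\gamma$ in the $(i,j)$ entry and by $\pm\gamma^{-1}$ in the $(j,i)$ entry, where $\gamma$ is determined by the arc. Every $\gamma\in\Gamma$ and both signs can be realized.

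Now perform two such moves with opposite signs, along arcs which are parallel except that one of them makes a detour around a meridian of $K$. When $K$ is ignored the two moves cancel, so the change is invisible. It realizes a matrix $\Xi$ with a single nonzero entry $\pm\gamma(\mu-1)\gamma'$, for arbitrary $\gamma,\gamma'\in\Gamma$. These elements span the kernel of $\Z\Gamma\to\Z Q$, because $\Gamma_0$ is the normal closure of $\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

Apply Lemma~\ref{lem:clasp} to the spherical handles, using the matrix $E$ of Proposition~\ref{prop:C0}(1). The intersection matrix of the spheres becomes $\Lambda'$, so (D2) holds. The entries of $E$ act as zero in $\g_{\rho_s}$ for $s\ge2$, so Lemma~\ref{lem:end} remains true. Choose $\epsilon\in(0,1)$ such that its conclusion holds for $4-\epsilon\le s<4$.

Let $\mathcal H_s\subset H_2(C;\g_{\rho_s})$ be the orthogonal complement of the spheres. The subgroup $\Gamma_0$ has finite index, so it has a finite generating set $\gamma_1,\dots,\gamma_t$. For $x\in\mathcal H_s$, put
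\[\zeta_s(x)=\sum_j\sum_{i=1}^t|x_j(1-\gamma_i)|^2,\]
where $j$ now runs over the ordinary and auxiliary handles. We claim that
\begin{equation}\label{eq:positive}
x\cdot x>0\qquad\text{if }s<4,\quad 0\neq x\in\mathcal H_s\quad\text{and}\quad\zeta_s(x)=0.
\end{equation}
To see this, split the local system orthogonally as $\g_{\rho_s}=V_0\oplus V_1$, where $V_0$ is the subspace fixed by $\Gamma_0$. The $V_1$-component of $x$ lies in the span of the spheres and is orthogonal to that span, so it is zero by (D2). By Lemma~\ref{lem:fixed}, $V_0$ has trivial holonomy. The inclusion $C\subset C_0$ embeds $H_2(C;\R)$ isometrically in $H_2(C_0;\R)$, matching the spheres. So \eqref{eq:positive} follows from Proposition~\ref{prop:C0}(2). The same argument shows that $\zeta_s$ is positive definite on $\mathcal H_s$ for $1\le s<4$, since then $V_0=0$.

Consider the pairs $(s,x)$ with $0\le s\le4-\epsilon$, $x\in\mathcal H_s$ and $|x|=1$, where the norm is that of the coefficient vector. They form a compact set, on which $x\cdot x$ and $\zeta_s(x)\geq0$ are continuous. By \eqref{eq:positive}, there is a positive integer $M'$ such that
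\[x\cdot x+M'\zeta_s(x)>0\]
on this set. The same inequality holds for all nonzero $x\in\mathcal H_s$ when $4-\epsilon\le s<4$, by Lemma~\ref{lem:end}.

Apply Lemma~\ref{lem:clasp} once more, to the diagonal matrix with entry $M'\sum_i(1-\gamma_i)$ for each ordinary or auxiliary handle and entry $0$ for each spherical handle. This leaves the intersection numbers with the spheres unchanged, and hence it preserves $\mathcal H_s$. It adds $M'\zeta_s$ to the form. Thus (D3) holds for $0\le s<4$. Condition (D1) holds because the image of $\rho_0$ is generated by $\mu_*$.

It remains to check that $N$ is a rational homology sphere. Since $Q$ is perfect, $H_1(C)$ is generated by $\mu$. The abelian representation $\rho_0$ is nontrivial on the torsion element $u_1$, so this cyclic group is finite. The form on $H_2(C;\R)$ is nonsingular on the span of the spheres and positive definite on its orthogonal complement. Hence $H_1(N;\R)=0$, that is, $N=Y_f(K)$ with $f\ne0$. Finally, $\rho_4(\mu)=1$ by construction.\qed

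\section{Proof of Theorem \ref{thm:A}}\label{sec:main}

We first record what a concordance from our knot must look like.

\begin{theorem}\label{thm:main}
Let $K\subset Y$ be the knot of Theorem~\ref{thm:C}. Suppose that $K$ is topologically concordant to a knot $K'\subset Y'$ in a homology cobordism $X$. Then there is a representation $\pi_1(X)\to SU(n)$ which is nontrivial on $\pi_1(Y')$.
\end{theorem}

\begin{proof}
The annulus has a normal bundle \cite[Section 9.3]{FQ}. Doing $f$-surgery along it gives an integral homology cobordism $W$ from $N=Y_f(K)$ to $N'=Y'_f(K')$. By Theorems~\ref{thm:B} and~\ref{thm:C}, for each $s<4$ there is an extension $\sigma_s\colon\pi_1(W)\to SU(n)$ of $\rho_s$ which is nontrivial on $\pi_1(N')$.

By compactness, these representations have a limit point $\sigma$ as $s\to4$, and $\sigma(\mu)=\rho_4(\mu)=1$. Since $f\neq0$, the trivial representation of $\pi_1(N')$ is isolated, so $\sigma$ is nontrivial on $\pi_1(N')$. Restrict $\sigma$ to the exterior of the annulus. It kills the meridian, so it descends to $\pi_1(X)$. The group of $K'$ surjects onto $\pi_1(N')$, so the resulting representation is nontrivial on $\pi_1(Y')$.
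\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem~\ref{thm:main}, $K$ is not topologically concordant to any knot in $S^3$. Let $K_j\subset Y$ be the connected sum of $K$ with $j$ right-handed trefoils. The knots $K_j$ have distinct signatures, so they are pairwise non-concordant. If $K_j$ were concordant to a knot $J\subset S^3$, then $K$ would be concordant to the connected sum of $J$ with $j$ left-handed trefoils.
\end{proof}

By a \emph{PL disk} in a topological 4-manifold we mean a properly embedded disk which is locally flat except at finitely many interior points, near each of which it is the cone on a knot.

\begin{corollary}\label{cor:PL}
Every integral homology $3$-sphere $Y\ne S^3$ contains a knot which bounds no PL disk in any topological homology $4$-ball with boundary $Y$. In particular, if $X$ is a compact contractible $4$-manifold and every knot in $\d X$ bounds a PL disk in $X$, then $\d X=S^3$.
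\end{corollary}

\begin{proof}
Given a PL disk, remove a neighborhood of an arc in the disk which passes through all the cone points. What remains is a concordance to a knot in $S^3$ (see \cite[Section 1]{HSZ}).
\end{proof}

We end by returning to links of linking number one. Links which are not concordant to links with unknotted components were constructed by Cha and Ruberman \cite{CR}. The following shows that any nontrivial knot can be the component in question.

\begin{corollary}\label{cor:link}
For every nontrivial knot $J_1\subset S^3$, there is a $2$-component link $J_1\sqcup J_2$ with linking number one which is not topologically concordant to any link whose first component is unknotted.
\end{corollary}

\begin{proof}
By the theorem of Gordon and Luecke \cite{GL}, the result $Y$ of $1$-surgery on $J_1$ is not $S^3$. Represent the knot $K\subset Y$ of Theorem~\ref{thm:C} by a knot $J_2\subset S^3\smallsetminus J_1$. Sliding $J_2$ over $J_1$ changes the linking number by $\pm1$, so we can make it equal to one. Suppose that $J_1\sqcup J_2$ is concordant to a link with unknotted first component. As in \cite[Lemma 2.4]{KKP}, $1$-surgery on the first annulus turns the second annulus into a concordance from $K$ to a knot in $S^3$. This contradicts Theorem~\ref{thm:main}.
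\end{proof}

\begin{remark}
The construction does not give a practical diagram of $K$. Also, Step 3 in the proof of Theorem~\ref{thm:B} uses that $W$ is an integral homology cobordism, and we make no claim about concordance in rational homology cobordisms.
\end{remark}

\end{document}
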